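\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{Coxeter Groups that Fibre over Every Finitely Presented Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Coxeter group of uniform exponent at least $3$ and large rank has, for every finitely presented group $Q$, a finite index subgroup that maps onto $Q$ with finitely generated kernel. When the exponents are only assumed to be bounded and at least $3$, the same holds for a Coxeter subgroup.
\end{abstract}

\maketitle

\section{Introduction}

We consider \emph{Coxeter groups}
\[
\langle a_1,\dots,a_r\mid a_i^2,\ (a_ia_j)^{m_{ij}} : i<j\rangle
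\]
of \emph{rank} $r$ with finite \emph{exponents} $m_{ij}$. A subset of the generators generates a \emph{Coxeter subgroup}, which is the Coxeter group with the corresponding exponents \cite{Davis}. We write $G_{(r,m)}$ when all exponents equal $m$.

\begin{defn}
A group $G$ \emph{virtually fibres over} a group $Q$ if some finite index subgroup of $G$ maps onto $Q$ with finitely generated kernel.
\end{defn}

Jankiewicz and Wise \cite{JW} proved that $G_{(r,m)}$ virtually fibres over $\Z$ when $m\geq3$ and $r$ is large. They deduced that a Coxeter group of large rank with $3\leq m_{ij}\leq M$ is \emph{incoherent}, meaning that some finitely generated subgroup is not finitely presented. We keep their hypotheses and replace $\Z$ by an arbitrary finitely presented group. The following combines Theorems~\ref{thm:uniform} and~\ref{thm:nonuniform}.

\begin{thm}\label{thm:intro}
For every $M$ there is $R$ with the following property. A Coxeter group $K$ of rank at least $R$ with $3\leq m_{ij}\leq M$ has a Coxeter subgroup that virtually fibres over every finitely presented group. If the exponents of $K$ are all equal, then $K$ itself does.
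\end{thm}

The class of quotients cannot be enlarged, and incoherence follows at once (Corollary~\ref{cor:incoherent}). Our rank bound is far from the known lower bound, and for unequal exponents we do not prove that $K$ itself has the property. Section~\ref{sec:last} discusses both points.

Virtual fibring over $\Z$ was developed further in \cite{JNW,Kielak}, and Fisher, Linton and S\'anchez-Peralta \cite{FLS}, building on \cite{JL}, determined exactly which two-dimensional Coxeter groups are coherent. These results do not produce fibrings over nonabelian groups. Rips \cite{Rips} realised every finitely presented $Q$ as the quotient of a hyperbolic group by a finitely generated normal subgroup. In his construction, and in refinements such as \cite{HW,Arenas}, the group is built from a presentation of $Q$. Here the group is prescribed in advance and only the finite index subgroup depends on $Q$.

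The random labelling and the use of Ramsey's theorem below follow \cite{JW}, and our finite generation argument is a form of Bestvina--Brady Morse theory \cite{BB}. Killing the holonomy of a lattice in a right-angled building by means of separability is an idea of Haglund \cite{Haglund}; see also \cite{Shepherd}.

\section{Preliminaries on Sections, Patterns, and Square Complexes}

\subsection{Sections of covers}
Let $L'\to L$ be a covering map of $2$-complexes, not necessarily connected. A \emph{section} over a subcomplex $J\subset L$ is a lift $J\to L'$ of the inclusion. When lifts of some vertices have been chosen, an edge is \emph{good} if it has a lift joining the chosen lifts of its endpoints. We use three standard facts.
\begin{enumerate}
\item[(S1)] If an edge occurs exactly once in the boundary of a $2$-cell, and the other edges of that boundary are good, then it is good.
\item[(S2)] Two sections over a connected subcomplex that agree at a vertex are equal.
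\item[(S3)] If $J\subset J'$ are connected and $\pi_1J\to\pi_1J'$ is onto, then each section over $J$ extends uniquely to $J'$.
\end{enumerate}

\begin{lem}\label{lem:fg}
Let $J\subset L$ be a finite subgraph. Suppose that, for every cover of $L$, each section over $J$ extends to $L$. Then every component of $L$ has finitely generated fundamental group.
\end{lem}
\begin{proof}
Given a component $L_0$, choose a finite connected graph $J_0$ with $J\cap L_0\subset J_0\subset L_0$. Cover $L_0$ by the connected cover corresponding to the image of $\pi_1J_0$, and cover the other components by the identity. There is a section over $J$, and hence over $L_0$. A connected cover with a section is trivial, so $\pi_1J_0\to\pi_1L_0$ is onto.
\end{proof}

\subsection{Complexes of bounded valence}
\begin{lem}\label{lem:K}
There is an absolute constant $d$ such that every finitely presented group $Q$ acts freely and cocompactly on a simply connected simplicial complex $\K$ whose vertices have valence at most $d$.
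\end{lem}
\begin{proof}
Write $Q$ as the fundamental group of a closed Riemannian $4$-manifold, and choose a maximal $\epsilon$-separated set. For small $\epsilon$, the open $\epsilon$-balls about its points are convex and cover the manifold, so their nerve is homotopy equivalent to the manifold. Comparing volumes shows that each ball meets at most $2\cdot5^4$ others. Let $\K$ be the universal cover of the nerve.
\end{proof}

\subsection{Patterns}
Let $\Gamma$ be a finite simplicial graph with edge set $E$, and let $E_f$ be the set of edges at a vertex $f$. An \emph{$f$-pattern} is a map $E_f\to\K^0$ whose image spans a simplex. For $\theta:E\to\K^0$, we write $\theta_f$ for its restriction to $E_f$. A subcomplex $\tau\subset\K$ \emph{carries} $\theta$ if the image of every $\theta_f$ spans a simplex of $\tau$.

A \emph{wedge} is a union of two intersecting closed simplices of $\K$, which may coincide. A \emph{pattern} is a map $E\to\K^0$ carried by a wedge. It is \emph{simple} if it is carried by a simplex. The number of patterns with a given value on a given edge is at most a constant $N_0$ that depends only on $\Gamma$.

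\subsection{Two theorems on negative curvature}
We quote the following results.

\begin{thm}[{\cite[Thm~III.$\mathcal C$.4.17]{BH}}]\label{thm:develop}
A complex of groups over a finite connected piecewise hyperbolic complex, whose local developments have curvature at most $-1$, is developable. Its simply connected development is $\mathrm{CAT}(-1)$.
\end{thm}

\begin{thm}[Agol \cite{Agol}, using \cite{HW}]\label{thm:agol}
If a hyperbolic group acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, then its quasiconvex subgroups are separable.
\end{thm}

\section{Main Theorem}

\begin{thm}\label{thm:uniform}
For every $m\geq3$ there is $R_m$ such that, if $r\geq R_m$, then each finite index subgroup of $G_{(r,m)}$ virtually fibres over every finitely presented group.
\end{thm}

In particular, the subgroup that maps onto $Q$ can be taken torsion-free.

\begin{cor}\label{cor:incoherent}
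For $r\geq R_m$, the group $G_{(r,m)}$ virtually fibres over $Q$ if and only if $Q$ is finitely presented. Moreover, $G_{(r,m)}$ is incoherent.
\end{cor}
\begin{proof}
The quotient of a finitely presented group by a finitely generated normal subgroup is finitely presented, which gives the first statement. Now let $Q$ be the direct square of a free group of rank two. It has a finitely generated subgroup that is not finitely presented. The preimage of this subgroup is finitely generated, and by the same fact it is not finitely presented.
\end{proof}

\begin{thm}\label{thm:nonuniform}
For every $M$ there is $R$ such that each Coxeter group of rank at least $R$ with $3\leq m_{ij}\leq M$ has a Coxeter subgroup that virtually fibres over every finitely presented group.
\end{thm}
\begin{proof}
Colour each pair of generators by its exponent. For large $R$, Ramsey's theorem gives some $m\leq M$ and $R_m$ generators whose pairs all have colour $m$. Apply Theorem~\ref{thm:uniform} to the subgroup they generate.
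\end{proof}

The proof of Theorem~\ref{thm:uniform} occupies the rest of this section. We first construct a graph $\Gamma$, and a graph product over $\Gamma$ that depends only on $m$. For each $Q$, we construct an action of this graph product that commutes with an action of $Q$. A random labelling converts it into an action of $G_{(r,m)}$. We then prove that the point stabilisers of the last action are finitely generated.

\subsection{A surface containing a good graph}
For an edge $e$ of a graph $\Gamma$, let $\Gamma_e$ be obtained by deleting both endpoints of $e$ and all edges at them.

\begin{lem}\label{lem:surface}
There is a closed surface $\Sigma$ tiled by $m$-gons, with $2m$ faces at each vertex and with simplicial $1$-skeleton, whose faces are coloured $b$ and $c$ so that adjacent faces differ. It has an induced subgraph $\Gamma$ of girth at least $7$, with all valences at least $2$, such that for each edge $e$ of $\Gamma$:
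\begin{enumerate}
\item $\Gamma_e$ is connected and $\pi_1\Gamma_e\to\pi_1\Sigma$ is onto;
\item each vertex of $\Sigma$ outside $\Gamma_e$ has a neighbour in $\Gamma_e$.
\end{enumerate}
\end{lem}
\begin{proof}
Tile the Euclidean or hyperbolic plane by regular $m$-gons with angles $\pi/m$, and colour the faces alternately. We declare some vertices \emph{white} and group the faces into \emph{blocks}.

Suppose $m\geq4$. Orient each edge so that its $b$-face is on the left. Every face is bounded by a directed $m$-cycle, so we can label the vertices by $\Z/m$ with labels increasing by $1$ along edges. The vertices labelled $0$ are white, and each face has exactly one of them. A block is the union of the faces at a white vertex. It is convex, with $2m(m-2)$ boundary edges.

Suppose $m=3$. Take the vertex set to be $\Z^2$, with edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. Call $(i,j)$ white if $i+2j\equiv0$ or $1\pmod5$. Each white vertex has exactly one white neighbour, and every triangle has a white vertex. A block is the union of the ten triangles meeting an adjacent pair of white vertices. It is convex, with $8$ boundary edges.

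In both cases the blocks tile the plane, and the nonwhite vertices induce the $1$-skeleton of this coarser tiling. A cycle in this graph encloses a block. Projection onto a convex set does not increase length, so the cycle has at least $8$ edges.

Let $\Sigma$ be the quotient by a torsion-free cocompact group of symmetries that preserves the face colours and the white vertices. By residual finiteness we may assume that its nontrivial elements move all points very far. Let $\Gamma$ be induced by the nonwhite vertices. It has the required girth and valences.

Let $e=ff'$. By convexity, a block containing $f$ and $f'$ contains $e$. So the open stars of $f$ and $f'$ in the block tiling are open discs with connected intersection, and their union is an open disc. Hence $\Sigma-\Gamma_e$ is a disjoint union of open discs, which gives (1). For (2), a white vertex has at least five neighbours in $\Gamma$, and each of $f,f'$ has at least two.
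\end{proof}

We fix $\Sigma$ and $\Gamma$ from now on.

\subsection{Weights on patterns}
Let $w$ be a function on patterns. For an $f$-pattern $\rho$, let $w(\rho)$ be the total weight of the patterns with $\theta_f=\rho$. For an edge $e=ff'$ and an $f'$-pattern $\kappa$, let $w(\rho,\kappa)$ be the total weight of those with $\theta_f=\rho$ and $\theta_{f'}=\kappa$. For $g\in\K^0$, let $w(g,e)$ be the total weight of those with $\theta(e)=g$.

\begin{lem}\label{lem:weights}
There is a $Q$-invariant function $w$ from patterns to nonnegative integers that is bounded in terms of $\Gamma$ alone, is positive on simple patterns, and satisfies
\begin{equation}\label{eq:indep}
w(\rho,\kappa)=\frac{w(\rho)\,w(\kappa)}{w(g,e)}
\qquad\text{whenever }e=ff'\text{ and }\rho(e)=\kappa(e)=g.
\end{equation}
\end{lem}
\begin{proof}
Let $e=ff'$, and let $\rho$ be a nonconstant $f$-pattern with $\rho(e)=g$. Define a simple pattern $\beta(\rho,e)$ as follows. For each neighbour $h\neq f'$ of $f$, all edges at $h$ receive the value $\rho(fh)$. All other edges receive $g$.

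This pattern restricts to $\rho$ at $f$. It can be nonconstant only at $f$ and at vertices of distance two from $f$, so by the girth condition it is never nonconstant at two adjacent vertices. It is constantly $g$ at each vertex outside the ball $D(f,e)$ of radius two about $f$ in $\Gamma-e$.

Since the girth is at least $7$, the balls $D(f,e)$ and $D(f',e)$ are disjoint and $e$ is the only edge joining them. Given also a nonconstant $f'$-pattern $\kappa$ with $\kappa(e)=g$, we can therefore define $\beta(\rho,\kappa)$ to agree with $\beta(\rho,e)$ on the edges meeting $D(f,e)$, and with $\beta(\kappa,e)$ on the others. It is carried by a wedge. Writing $\bar g$ for the constant pattern, consider the signed weight function
\[
T(\rho,\kappa)=\beta(\rho,\kappa)+\bar g-\beta(\rho,e)-\beta(\kappa,e).
\]
Each vertex, and each edge other than $e$, avoids one of the two balls. It follows that adding $T(\rho,\kappa)$ to a weight function leaves the weights of all $z$-patterns unchanged, for every vertex $z$. It also leaves unchanged the weights of all pairs of adjacent nonconstant patterns, except that $w(\rho,\kappa)$ increases by $1$.

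Let $1/\epsilon$ be a large integer. Let $w_0$ equal $1$ on constant patterns, $\epsilon$ on the patterns $\beta(\rho,e)$, $\epsilon^3$ on the remaining simple patterns, and $0$ elsewhere. For nonconstant $\rho$ and $\kappa$ we have
\[
\epsilon\leq w_0(\rho)\leq N_0\epsilon,\qquad
1\leq w_0(g,e)\leq N_0,\qquad
w_0(\rho,\kappa)\leq N_0\epsilon^3.
\]
Thus $t(\rho,\kappa)=w_0(\rho)w_0(\kappa)/w_0(g,e)-w_0(\rho,\kappa)$ lies in $(0,N_0^2\epsilon^2]$. Put
\[
w=w_0+\sum t(\rho,\kappa)\,T(\rho,\kappa),
\]
summing over all such pairs at all edges. Each pattern occurs in boundedly many terms, and only patterns of weight $\epsilon$ are subtracted. So for a suitable $\epsilon$ depending only on $\Gamma$, the function $w$ is nonnegative, and is positive on simple patterns.

Equation~\eqref{eq:indep} holds when $\rho$ and $\kappa$ are nonconstant. For fixed $(g,e)$, the matrices formed by its two sides have the same row sums and the same column sums. Hence it also holds in the remaining row and column. Finally, $w_0(g,e)$ is a bounded multiple of $\epsilon^3$, so the values of $w$ have a common denominator that depends only on $\Gamma$. Multiply by it.
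\end{proof}

A pattern is \emph{admissible} if its weight is positive.

\subsection{An action of a graph product}
Given a group $F$, let $B$ be the free product of copies $F_f$ of $F$, one for each vertex of $\Gamma$, modulo the relations $[F_f,F_{f'}]=1$ for adjacent $f,f'$. This subsection is devoted to the following.

\begin{prop}\label{prop:Y}
There is a finite group $F$, depending only on $\Gamma$, with the following property. For each $Q$ and $\K$ as in Lemma~\ref{lem:K}, there is a transitive right $B$-set $Y$ with a commuting left $Q$-action, and a $Q$-equivariant map $y\mapsto\theta^y$ with finite fibres from $Y$ onto the admissible patterns, such that:
\begin{enumerate}
\item the patterns of the elements of $yF_f$ are exactly the admissible $\theta$ with $\theta_f=\theta^y_f$;
\item for each $y$, each edge $ff'$ and each $\theta$, the pairs $(a,a')\in F_f\times F_{f'}$ with $\theta^{yaa'}=\theta$ are the edges of a connected or empty bipartite graph.
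\end{enumerate}
\end{prop}

\begin{proof}
\emph{A square complex.} Since the weights are bounded, there is an integer $q$ depending only on $\Gamma$ such that
\[
n(\theta)=q\,w(\theta)\Big/\prod_f w(\theta_f)
\]
is an integer at least $2$ for every admissible $\theta$. Our complex $Z$ has three kinds of vertices.
\begin{itemize}
\item There is one \emph{grid} $(g,e)$ for each $g\in\K^0$ and $e\in E$.
\item There are $w(\rho)$ \emph{$f$-panels} with pattern $\rho$, for each $f$-pattern $\rho$. Each is joined to the grids $(\rho(e),e)$ with $e\in E_f$.
\item For each admissible $\theta$, and each choice of an $f$-panel with pattern $\theta_f$ for every $f$, there are $n(\theta)$ \emph{chambers} with pattern $\theta$. Each is joined to the chosen panels.
\end{itemize}
For each chamber and each $e=ff'$, attach a square through the chamber, its $f$-panel, the grid $(\theta(e),e)$ and its $f'$-panel. The group $Q$ acts freely and cocompactly on $Z$. The complex is connected, since $\K$ is connected and all simple patterns occur.

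The link of a chamber is $\Gamma$. Each panel is joined to exactly $q$ chambers, and its link is complete bipartite. The link of the grid $(g,ff')$ has $w(g,ff')$ vertices of each of the types $f$ and $f'$. By \eqref{eq:indep}, any two vertices of different types are joined by exactly $\mu=q/w(g,ff')$ edges, which correspond to chambers.

\emph{A branched cover.} Number each such family of $\mu$ parallel edges by $\Z/\mu$, in a $Q$-invariant way, so that edges with the same pattern receive consecutive numbers. The numbering defines a $\Z/\mu$-cover of the link: an edge from $P$ to $P'$ numbered $l$ lifts to edges from $(P,i)$ to $(P',i+l)$. This cover is the complete bipartite graph $K_{q,q}$.

In the link, the edges with a given pattern $\theta$, if there are any, form a connected graph. Since $n(\theta)\geq2$, this graph contains two parallel edges with consecutive numbers. Therefore:
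\begin{equation}\label{eq:conn}
\text{the edges of $K_{q,q}$ with pattern $\theta$ form a connected or empty graph.}
\end{equation}

The numbers are the twisting elements of a complex of groups over $Q\backslash Z$, with group $\Z/\mu$ at each grid and trivial groups elsewhere. Its local development at a grid is the cone on $K_{q,q}$. Metrise each square as a symmetric hyperbolic quadrilateral with angle $\pi/3$ at the chamber and three right angles. Every cycle in a link of a local development then has length at least $2\pi$.

By Theorem~\ref{thm:develop}, the fundamental group $U$ of this complex of groups acts properly and cocompactly on a $\mathrm{CAT}(-1)$ development $\Delta$. So $U$ is hyperbolic. With Euclidean squares $\Delta$ is a $\mathrm{CAT}(0)$ square complex, so Theorem~\ref{thm:agol} applies to $U$. There is an epimorphism $U\to Q$ and an equivariant map $\Delta\to Z$, which is an isomorphism on links except at grids. We pull back patterns and terminology to $\Delta$.

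\emph{Frames.} Consider the subgraph of $\Delta$ formed by the $f$-panels and the edges joining them to grids. Its components are locally convex, and so are convex trees. We call them \emph{$f$-trees}.

Let $T$ be an $f$-tree. Among the chambers whose $f$-panel lies in $T$, declare two equivalent if they share an $f'$-panel for some neighbour $f'$ of $f$. The classes of the equivalence relation so generated are the \emph{branches} of $T$. Grid links are complete bipartite and $T$ is a tree, so each branch contains exactly one chamber at each $f$-panel of $T$. In particular there are $q$ branches.

The stabiliser of $T$ acts cocompactly on $T$. Hence the kernel of its action on the branches is quasiconvex, and so is separable in $U$. There are finitely many orbits of trees. Thus $U$ has a finite index normal subgroup $U_0$ in which the stabiliser of each tree fixes all of its branches.

A \emph{frame} $\psi$ is a $U_0$-invariant choice, for every tree $T$, of a bijection $\psi_T$ from $\Z/q$ to the branches of $T$. Frames exist, there are finitely many, and $U$ permutes them. Let $\widehat Y$ be the set of pairs $(\gamma,\psi)$ consisting of a chamber of $\Delta$ and a frame.

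Put $F=\mathrm{Sym}(\Z/q)\times\Z/q$. Let $T$ contain the $f$-panel of $\gamma$, and let $\psi_T(i)$ be the branch containing $\gamma$. An element $(\pi,k)\in F_f$ acts on $(\gamma,\psi)$ in two steps. It replaces $\psi_{T'}$ by $\psi_{T'}\circ\pi$ for all $T'\in U_0T$. It then replaces $\gamma$ by the chamber at the same $f$-panel whose branch has number $i+k$ in the new frame. This is a right action that commutes with $U$.

Let $f'$ be adjacent to $f$. The action of $F_f$ does not change the $ff'$-grid of $\gamma$, the $f'$-tree and $f'$-branch of $\gamma$, or the frame on $f'$-trees. A chamber at a given $ff'$-grid is determined by its $f$-branch and its $f'$-branch. Hence $F_f$ and $F_{f'}$ commute, and $B$ acts on $\widehat Y$.

The action is transitive. The elements with $\pi=1$ carry $\gamma$ to any chamber without changing $\psi$, and on reaching a tree $T$ we can change $\psi$ arbitrarily on $U_0T$.

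Let $Y$ be the quotient of $\widehat Y$ by $\ker(U\to Q)$, and let $\theta^y$ be the pattern of the chamber. The fibres are finite, because $Q$ has finitely many orbits on $Y$ and acts freely on patterns. An $F_f$-orbit visits all chambers at a panel, which gives (1). The $f$-branch of the chamber of $(\gamma,\psi)aa'$ depends only on $a$, its $f'$-branch depends only on $a'$, and all branches occur. So the graph in (2) is the pullback of the graph in \eqref{eq:conn} under surjections of the two vertex classes, and (2) follows.
\end{proof}

\subsection{A random labelling}
Let $V$ be the vertex set of $\Sigma$, and put $F_z=1$ for the vertices $z$ outside $\Gamma$, which we continue to call white. Since $\Gamma$ is induced, $F_z$ and $F_{z'}$ commute whenever $z$ and $z'$ are adjacent in $\Sigma$.

\begin{lem}\label{lem:random}
There are a group $A=(\Z/m)^n$ and maps $\chi_z:A\to F_z$, for $z\in V$, with the following property. Given $z\neq z'$, $a\in F_z$, $a'\in F_{z'}$ and $u,v_1,v_2\in A$, there is $v\in A$ such that, for $j=1,2$, the element $\delta_j=v-v_j$ has order $m$ and
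\[
\chi_{z'}(u+k\delta_j)=a',\qquad \chi_z(v_j+k\delta_j)=a\qquad(1\leq k<m).
\]
In particular, each $\chi_z$ is onto.
\end{lem}
\begin{proof}
Choose all values independently and uniformly. Fix the given data. Each $v$ prescribes at most $4m$ values, and does so consistently, so these requirements hold with probability at least $|F|^{-4m}$.

For $1\leq k<m$, an equation $kv=u_0$ has at most $2^{-n}|A|$ solutions $v$. Hence, for large $n$, both $\delta_j$ have order $m$ for at least half of all $v$. Also, each $v$ shares a prescribed value with at most $8m^22^{-n}|A|$ elements of $A$. We can therefore select $2^n/16m^2$ candidates $v$, with both $\delta_j$ of order $m$, whose requirements are independent. The probability that the lemma fails for some data is at most
\[
|V|^2|F|^2m^{3n}\bigl(1-|F|^{-4m}\bigr)^{2^n/16m^2},
\]
which tends to $0$ as $n\to\infty$.
\end{proof}

We set $R_m=|A|+2$. This number depends only on $m$.

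\subsection{A cover of the presentation complex}
Let $r\geq R_m$ and $G=G_{(r,m)}$. Call two of the generators $b$ and $c$, and let $S$ be the set of the others. Choose a surjection $s\mapsto\alpha_s$ from $S$ to $A$.

Let $\Omega$ be the set of triples $(\vec e,x,y)$, where $\vec e$ is an oriented edge of $\Sigma$, $x\in A^V$ and $y\in Y$. Suppose $\vec e$ runs from $z$ to $z'$. The generator $b$ replaces $\vec e$ by the other edge that leaves $z$ along the $b$-face of $\vec e$, and it fixes $x$ and $y$. The generator $c$ acts in the same way using the $c$-face. A generator $s\in S$ reverses $\vec e$, fixes the coordinates of $x$ other than $x_z$ and $x_{z'}$, and makes the replacements
\[
x_z\mapsto\alpha_s-x_z,\qquad
x_{z'}\mapsto\alpha_s-x_{z'},\qquad
y\mapsto y\,\chi_z(\alpha_s-x_z)\,\chi_{z'}(x_{z'})^{-1}.
\]
These maps are involutions without fixed points, and they commute with the action of $Q$ on $Y$. We describe two kinds of orbits, and in doing so verify the relations of $G$.

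\emph{Sheets.} Fix $x$, $y$ and $s$. Let $x^z$ be obtained from $x$ by replacing $x_z$ with $\alpha_s-x_z$. The triples
\[
\bigl(\vec e,\ x^z,\ y\chi_z(x_z)^{-1}\bigr),\qquad z\text{ the initial vertex of }\vec e,
\]
form an orbit of $\langle s,b,c\rangle$ that projects bijectively to the oriented edges of $\Sigma$. Every orbit has this form. So $(sb)^m$, $(sc)^m$ and $(bc)^m$ act trivially. We call this orbit a \emph{sheet over $y$}, and call $\theta^y$ its pattern.

\emph{Residues.} Fix an edge $zz'$, the coordinates of $x$ outside $\{z,z'\}$, and elements $\lambda\in A$ and $y_0\in Y$. For $u,v\in A$, consider the triples given by
\begin{align*}
u&:\quad \vec e=(z,z'),\quad x_z=u+\lambda,\quad x_{z'}=u,\quad y=y_0\chi_{z'}(u);\\
v&:\quad \vec e=(z',z),\quad x_z=v,\quad x_{z'}=v+\lambda,\quad y=y_0\chi_z(v).
\end{align*}
As $F_z$ and $F_{z'}$ commute, $s$ interchanges $u$ and $v$ exactly when $u+v+\lambda=\alpha_s$. In that case $u$ and $v$ lie in a sheet for $s$ over
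\begin{equation}\label{eq:over}
y_0\,\chi_{z'}(u)\,\chi_z(v).
\end{equation}
These triples form an orbit of $\langle S\rangle$, called a \emph{residue}, and every orbit has this form. The element $ss'$ translates $u$ by $\alpha_{s'}-\alpha_s$ and $v$ by its negative, so $(ss')^m$ acts trivially.

Thus $G$ acts on $\Omega$. Form the corresponding cover of the presentation complex of $G$. Each $\langle b,c\rangle$-orbit is free, so it spans a simply connected subcomplex, which we collapse to a point. Also collapse the cells for the relators $s^2$ to edges, and identify $2$-cells with the same boundary. Call the result $L$. The fundamental groups of its components are the point stabilisers of $G$ on $\Omega$.

The vertices of $L$ are the triples $(z,x,y)\in V\times A^V\times Y$. We regard sheets and residues as subcomplexes of $L$. A sheet is a copy of $\Sigma$. A residue lies over an edge of $\Sigma$, and in it each vertex $u$ is joined to each vertex $v$. Every edge of $L$ lies in one sheet and one residue.

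A vertex over $z$ lies in exactly one residue over each edge of $\Sigma$ at $z$, and every sheet through the vertex has an edge in that residue at that vertex. Since $\chi_z$ is onto:
\begin{equation}\label{eq:sees}
\text{the sheets through $(z,x,y)$ lie over exactly the elements of $yF_z$.}
\end{equation}

A \emph{box} in a residue is the full subgraph spanned by the vertices $u\in\chi_{z'}^{-1}(a')$ and $v\in\chi_z^{-1}(a)$, for some $a'$ and $a$. By \eqref{eq:over}, all its edges lie in sheets over the same element of $Y$.

Fix an arbitrary cover of $L$. All sections refer to this cover.

\begin{lem}\label{lem:box}
A section over a box extends uniquely to its residue.
\end{lem}
\begin{proof}
Consider two edges joining $u$ to $v_j$ and to $v$, and suppose that $\delta=v-v_j$ has order $m$. They lie on a $2$-cell of the residue whose boundary is an embedded cycle with vertices $u+k\delta$ and $v_j+k\delta$, for $k\in\Z/m$.

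Let $u$ be outside the box. Choose its lift so that one edge from $u$ to a vertex $v_1$ of the box is good. Consider any other edge from $u$ to a vertex $v_2$ of the box. Lemma~\ref{lem:random} provides a vertex $v$ of the box such that, for $j=1,2$, the $2$-cell through $uv_j$ and a fixed edge $uv$ has all its vertices other than $u$ in the box. By (S1), first $uv$ and then $uv_2$ is good. Treat the vertices on the other side of the residue in the same way. Now all edges that meet the box are good.

Given any remaining edge $uv_1$, apply Lemma~\ref{lem:random} with $v_2=v_1$. We obtain a $2$-cell through $uv_1$ whose other vertices all lie in the box. Its other edges are good, so $uv_1$ is good. Uniqueness follows from (S2).
\end{proof}

\subsection{Extending sections}
For a set $\Theta$ of admissible patterns, a \emph{$\Theta$-sheet} is a sheet whose pattern lies in $\Theta$. Let $L(\Theta)$ be the full subgraph of $L^1$ spanned by the vertices of the $\Theta$-sheets. Say that a $z$-pattern \emph{occurs in $\Theta$} if it is the restriction of a member of $\Theta$. By \eqref{eq:sees} and Proposition~\ref{prop:Y}(1), a vertex $(z,x,y)$ with $z\in\Gamma$ lies in $L(\Theta)$ exactly when $\theta^y_z$ occurs in $\Theta$. If $z$ is white, it does so exactly when $\theta^y\in\Theta$.

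\begin{lem}\label{lem:step}
Let $\theta$ be admissible, and let $e=ff'$ be an edge of $\Gamma$. Suppose that:
\begin{enumerate}
\item $\theta_z$ occurs in $\Theta$ for every vertex $z$ of $\Gamma_e$;
\item either $\theta_f$ or $\theta_{f'}$ occurs in $\Theta$, or else no member of $\Theta$ takes the value $\theta(e)$ on $e$.
\end{enumerate}
Then each section over $L(\Theta)$ extends uniquely to $L(\Theta\cup\{\theta\})$.
\end{lem}
\begin{proof}
Call the vertices of $L(\Theta)$ \emph{old}, and call a residue \emph{old} if it has an old vertex. An old residue $C$ contains an edge of a $\Theta$-sheet, and hence contains a box lying in $L(\Theta)$. Its old vertices span a connected graph. By Lemma~\ref{lem:box} and (S2), the given section over this graph extends to a section $\varphi_C$ over $C$.

Consider a $\theta$-sheet. Its copy of $\Gamma_e$ lies in $L(\Theta)$ by (1). By Lemma~\ref{lem:surface}(1) and (S3), the section extends uniquely from this copy to the sheet.

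Let $p$ be a vertex of the sheet over some $z\notin\Gamma_e$. Fix a neighbour $z_0\in\Gamma_e$ of $z$, and let $C$ be the residue through $p$ over $zz_0$. An edge of the sheet joins $p$ to an old vertex of $C$, so the extension takes the value $\varphi_C(p)$ at $p$. This value does not depend on the sheet, and it is the given value if $p$ is old. We have thus found lifts of all vertices of $L(\Theta\cup\{\theta\})$ for which the edges of $L(\Theta)$ and of the $\theta$-sheets are good, and no other choice is possible.

Any remaining edge of $L(\Theta\cup\{\theta\})$ lies in a residue $C$ that contains an edge of a $\theta$-sheet. Let $J\subset C$ be the union of all such edges. By \eqref{eq:over}, $J$ is a union of boxes. It is connected: this is Proposition~\ref{prop:Y}(2) if $C$ lies over an edge of $\Gamma$, and otherwise all boxes of $C$ share one side. So the lifts over $J$ extend to a section over $C$, by Lemma~\ref{lem:box} and (S2). Every vertex of $C\cap L(\Theta\cup\{\theta\})$ is old or lies in $J$. Hence we are done if $C$ is not old.

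If $C$ is old, it suffices to find an old vertex in $J$, for then the section just obtained is $\varphi_C$. There are three cases.
\begin{itemize}
\item If $C$ lies over an edge with an endpoint in $\Gamma_e$, use (1).
\item If $C$ lies over an edge $zz'$ with $z'$ white, then all vertices of $C$ over $z$ have the same $Y$-coordinate. One of them is old, so all of them are.
\item If $C$ lies over $e$, then by \eqref{eq:over} and Proposition~\ref{prop:Y}(1), all sheets with an edge in $C$ have patterns with the same value on $e$. These include a $\theta$-sheet and a $\Theta$-sheet. By (2), one of $\theta_f,\theta_{f'}$ occurs in $\Theta$. \qedhere
\end{itemize}
\end{proof}

For a wedge $\tau$, let $L(\tau)=L(\Theta)$, where $\Theta$ is the finite set of admissible patterns carried by $\tau$. A vertex $g$ of $\K$ is a wedge that carries only $\bar g$. The graph $L(g)$ is finite.

\begin{prop}\label{prop:wedge}
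If $g_0$ is a vertex of a wedge $\tau$, then each section over $L(g_0)$ extends uniquely to $L(\tau)$.
\end{prop}
\begin{proof}
Write $\tau=\sigma\cup\sigma'$ with $g_0\in\sigma$. Order the vertices of $\tau$, starting with $g_0$ and listing those of $\sigma$ first. For $g\in\sigma$ with $g\neq g_0$, put $g^-=g_0$. For $g\notin\sigma$, let $g^-$ be a vertex of $\sigma\cap\sigma'$. Then $g^-<g$, and any simplex of $\tau$ whose last vertex is $g$ spans a simplex of $\tau$ together with $g^-$.

Order $E$ arbitrarily, and order the pairs $(g,e)$ lexicographically. The \emph{height} of a pattern or $z$-pattern $\rho$ in $\tau$ is the largest pair $(\rho(e),e)$. Suppose a $z$-pattern $\rho$ has height $(g,e)$ with $g\neq g_0$. Let $\rho^\flat$ be its extension by the value $g^-$ on all other edges. This is a simple pattern carried by $\tau$, so it is admissible, and it has height $(g,e)$.

Start with $\Theta=\{\bar g_0\}$, and add the other admissible patterns carried by $\tau$ in order of increasing height. For the height $(g,e)$, where $e=ff'$, use the following order:
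\begin{itemize}
\item first the pattern $\theta^0$ that equals $g$ on $e$ and $g^-$ elsewhere;
\item then the patterns $\rho^\flat$, for $f$-patterns and $f'$-patterns $\rho$ of this height;
\item then all the rest.
\end{itemize}
We check that Lemma~\ref{lem:step} applies at each step, with the edge $e$.

If $\theta$ has height $(g,e)$ and $z\in\Gamma_e$, then $\theta_z$ has smaller height. So $\theta_z$ is constantly $g_0$, or $(\theta_z)^\flat$ has already been added. This gives condition~(1).

No earlier pattern equals $g$ on $e$, so condition~(2) holds for $\theta^0$. Each $\rho^\flat$ agrees with $\theta^0$ at one endpoint of $e$. Each remaining $\theta$ agrees at $f$ with $(\theta_f)^\flat$. So condition~(2) holds for these patterns too.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}
\begin{proof}
We first show that the point stabilisers of $G$ on $\Omega$ are finitely generated. By Proposition~\ref{prop:wedge}, each edge $gg'$ of $\K$ determines a bijection between the sections over $L(g)$ and those over $L(g')$. Applying the proposition to a triangle shows that these bijections compose to the identity around it.

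As $\K$ is simply connected, any section over $L(g_0)$ therefore belongs to a family of sections $\varphi_g$ over the graphs $L(g)$ that correspond along all edges. For each wedge $\tau$, there is then a unique section $\varphi_\tau$ over $L(\tau)$ that extends $\varphi_g$ for every vertex $g\in\tau$. By uniqueness, $\varphi_\tau$ extends $\varphi_{\tau'}$ whenever $\tau'\subset\tau$.

These sections agree wherever they overlap. Consider a vertex $(z,x,y)$ with $z\in\Gamma$, and let $\sigma$ be the simplex spanned by the image of $\theta^y_z$. The vertex lies in $L(\sigma)$, and it lies in $L(\tau)$ only if $\sigma\subset\tau$. So all the $\varphi_\tau$ agree on it. If a vertex over a white $z$ lies in both $L(\tau)$ and $L(\tau')$, then so does the $1$-skeleton of any sheet through it, and agreement follows from (S2).

Every edge of $L$ lies in a sheet, and hence in some $L(\tau)$. So each section over the finite graph $L(g_0)$ extends to $L^1$, and thus to $L$. Lemma~\ref{lem:fg} now gives finite generation.

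Next we bound the number of components of $L$. If a component contains a sheet over $y$, then by \eqref{eq:sees} it contains a sheet over each element of each $yF_f$. Since $B$ is transitive on $Y$, every component contains a sheet over any given $y$. Hence there are at most $\nu=r|A|^{|V|}$ components. This bound does not depend on $Q$.

The group $Q$ acts freely on $\Omega$ with finitely many orbits. Fix $\omega\in\Omega$. The subgroup $G_0=\{h\in G:\omega h\in Q\omega\}$ has finite index in $G$, and the formula $\omega h=\phi(h)\omega$ defines a homomorphism $\phi:G_0\to Q$. Its kernel is the stabiliser of $\omega$, which is finitely generated. Its image is the stabiliser of the orbit $\omega G$, which has index at most $\nu$ in $Q$.

It remains to obtain a surjection. Let $G_1\leq G$ have finite index, let $Q$ be finitely presented, and choose a prime $\ell>\nu\,[G:G_1]$. Apply the construction to the finitely presented group $\widehat Q=Q^\ell\rtimes\Z/\ell$, where $\Z/\ell$ permutes the factors cyclically. We obtain a homomorphism $\phi:G_0\cap G_1\to\widehat Q$ with finitely generated kernel, whose image $H$ has index less than $\ell$.

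The normal core of $H$ has index prime to $\ell$. So it contains $\Z/\ell$, and with it the commutators $(g,g^{-1},1,\dots,1)$ for all $g\in Q$. Thus $H\cap Q^\ell$ projects onto the first factor $Q$. The kernel of this projection has finite index in $Q^{\ell-1}$, so it is finitely generated. Therefore the finite index subgroup $\phi^{-1}(H\cap Q^\ell)$ of $G_1$ maps onto $Q$ with finitely generated kernel.
\end{proof}

\section{The rank threshold and unequal exponents}\label{sec:last}

\subsection{The threshold}
The value of $R_m$ given by the proof is enormous, and some lower bound on the rank is necessary. A two-dimensional Coxeter group is coherent exactly when all of its infinite Coxeter subgroups have nonpositive Euler characteristic \cite{FLS,JL}. For $r\geq3$ and $m\geq3$, the Euler characteristic
\[
1-\frac r2+\frac{r(r-1)}{4m}
\]
of $G_{(r,m)}$ is positive exactly when $r\geq2m-1$. By Corollary~\ref{cor:incoherent}, the conclusion of Theorem~\ref{thm:uniform} therefore fails for $r\leq2m-2$. We do not know whether it holds at the first possible rank.

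\begin{prob}
Does every incoherent $G_{(r,m)}$ with $m\geq3$ virtually fibre over every finitely presented group?
\end{prob}

\subsection{Unequal exponents}
The action on $\Omega$ lets all generators in $S$ act on the oriented edges of $\Sigma$ by the same involution, and it uses a single group $A$ of exponent $m$. Both features rely on equal exponents. This is why Theorem~\ref{thm:nonuniform}, like the argument of \cite{JW}, passes to a Coxeter subgroup.

\begin{prob}
Does every Coxeter group with $3\leq m_{ij}\leq M$ and sufficiently large rank itself virtually fibre over every finitely presented group?
\end{prob}

\end{document}
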